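# Néel Order in the Doped t-J Model

Claude

*Autonomous unpublished manuscript*

**Abstract**

By filling each hole world line with a suitably chosen spin, we show that the lightly doped spin-1/2 t-J model is a weak perturbation, with positive weights, of the Heisenberg antiferromagnet. Its spin correlations therefore have the Néel sign at all distances, in every dimension. We then prove that Néel long range order survives a small nonzero density of mobile holes at low positive temperature, for any $t/J$. This holds for nearest neighbor exchange in $d\ge4$, and in $d=3$ when the exchange has an arbitrarily weak, rapidly decaying unfrustrated tail.

---

Magnetic order in undoped antiferromagnets is by now well understood. Reflection positivity gives Néel order for the Heisenberg model in $d\ge3$ [1,2], and the ground state of the spin-1/2 square lattice was recently settled by a computer-assisted proof [3]. Mishra and Senthilkumar [4] have reached the half-filled Hubbard model at strong coupling, at $T=0$ for $d\ge2$ and at $T>0$ for $d\ge4$. The doped case is harder. A chemical potential for holes destroys reflection positivity, and moving holes bring a sign problem [5]. We know of no proof that Néel order persists when the Heisenberg antiferromagnet is uniformly doped with mobile holes. Liu [6] took a Néel background as an assumption and obtained, in a Hartree approximation, a damped $\sigma$-model in which doping destroys the order. Shraiman and Siggia [7] argued that holes twist it into a spiral.

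In this paper we treat the static part of this problem, for dilute holes at fixed temperature, without approximation. Our passage from finite scales to all scales follows the plan of Ref. 4: measured spins, a bound on spin currents, harmonic coordinates on the sphere, a local Gaussian domination derived from real stability, and an induction on scales. That work uses the positivity and stability of the half-filled model itself, which doping removes. The new ingredients here are a filling rule that restores positivity and a monotonicity argument that needs stability only inside hole-free boxes. No result of Refs. 3 and 4 is assumed.

We use the hole representation $c_{x\sigma}=f_x^\dagger b_{x\sigma}$, with one fermion or one boson on each site of $\Lambda=(\mathbb Z/L)^d$, $L$ even. Put $\eta_x=(-1)^{x_1+\dots+x_d}$ and $n_x=1-f_x^\dagger f_x$. In units $J=1$,

$$H=t\sum_{\langle xy\rangle,\sigma}\big(f_y^\dagger f_x b_{x\sigma}^\dagger b_{y\sigma}+{\rm h.c.}\big)-\sum_{\{x,y\}}J_{xy}P_{xy}-\frac{\ln z}{\beta}\sum_x f_x^\dagger f_x ,\tag{1}$$

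$$P_{xy}=\tfrac14n_xn_y+\eta_x\eta_y\,\mathbf S_x\cdot\mathbf S_y,\qquad J_{xy}=\mathbf 1_{|x-y|_1=1}+\kappa\sum_{k\in\mathbb Z^d}e^{-\sqrt{|x-y+kL|_1}} .\tag{2}$$

Here $t\ge0$, $0\le\kappa\le1$, and $z$ is the hole fugacity. For $\kappa=0$ this is the usual t-J model. Let $\delta$ be the mean hole density in the Gibbs state, and let $\mathbf N_q=|q|^{-1}\sum_{x\in q}\eta_x\mathbf S_x$ for a set $q$ of sites. We shall prove two statements.

*(A) In every dimension, if $z\le z_0=\exp[-C_d(1+\beta t+\beta t^2)]$, then for all $L$, all sites and all imaginary times $0\le\tau\le\beta$,*

$$\eta_x\eta_y\langle\mathbf S_x(\tau)\cdot\mathbf S_y\rangle>0 .\tag{3}$$

*(B) For each $d\ge3$ there are $\beta_0,\kappa_0>0$, depending only on $d$, with the following property. Let $\beta_0\le\beta<\infty$, $t\ge0$ and $0\le\kappa\le\kappa_0$, with $\kappa>0$ if $d=3$. Then there is $\delta_0>0$ such that, for $0\le\delta\le\delta_0$ and $L\to\infty$ through powers of 2,*

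$$\liminf\ \langle|\mathbf N_\Lambda|^2\rangle\ge10^{-6}.\tag{4}$$

Constants $C_d,c_d$ depend only on $d$. Constants $C,c$ may also depend on $\beta,t,\kappa$, but never on $L$ or $z$.

We need three standard inequalities. The Schatten norms obey $\|e^A\|_p\le\|e^{{\rm Re}A}\|_p$ [8]. With Hölder's inequality this gives, for $s_j\ge0$ and $\sum s_j=\beta$,

$$\Big|{\rm Tr}\prod_jO_je^{s_jA}\Big|\le\prod_j\|O_j\|\ {\rm Tr}\,e^{\beta\,{\rm Re}A}.\tag{5}$$

For Hermitian $X$, the product $e^Xe^{-H}$ is the time-ordered exponential of $X-e^{sX}He^{-sX}$, $0\le s\le1$. The same argument therefore gives, for $\beta\ge1$,

$$\ln\langle e^X\rangle\le\sup_{0\le s\le1}\|\cosh(s\,{\rm ad}X)H-H\|+\frac1\beta\ln\frac{{\rm Tr}\,e^{-\beta(H-X)}}{{\rm Tr}\,e^{-\beta H}} .\tag{6}$$

Finally, the undoped Hamiltonian $H_0$ satisfies Gaussian domination [1,9]. If $h=\nabla^*g$, where $\nabla^*$ is the adjoint of the lattice gradient, then

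$${\rm Tr}\,e^{-\beta(H_0-\sum h_x\eta_xS^z_x)}\le e^{\beta\|g\|^2/2}\ {\rm Tr}\,e^{-\beta H_0}.\tag{7}$$

The tail in (2) is allowed here, since $e^{-\sqrt s}$ is a positive mixture of exponentials and so is reflection positive [9].

We first remove the signs. Replace $b_{x\downarrow}$ by $\eta_xb_{x\downarrow}$, so that $\eta_xS_x^\pm$ becomes $S_x^\pm$. From now on $S^\pm$ refers to this basis. Then $2P_{xy}$ equals $S_x^+S_y^-+S_x^-S_y^+$ plus the projector on occupied states with $\eta_xS^z_x=\eta_yS^z_y$.

Expand the trace in the hopping and the exchange. We allow a fixed list of operators $S_x^\pm$ inserted at given times. At time 0 we also allow positive diagonal one-site factors, each with values within a ratio 4 of one another. Without holes, a term of the expansion is a *history* [10]: a finite set of *links*, each consisting of a bond and a time and having weight $\frac12J_{xy}d\tau$, together with compatible spin trajectories. Call this positive measure $w$. With holes, a term also contains closed hole world lines, or *cycles*, which avoid the links and insertions. Each hop has a weight of modulus $t\,d\tau$. All signs, from Fermi statistics and from the phase string [5], factorize over the cycles.

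Now fill each cycle with the spin carried by the majority of the electrons it hops over, choosing up in a tie. The result is a history without holes. A hop over a minority spin becomes a link. A hop over a majority spin leaves no trace, and we call it *silent*.

Consider a family of cycles with $N$ holes, $n_1$ silent hops and $n_2$ other hops. Its weight relative to $w$ has modulus at most $(4z)^N(t\,d\tau)^{n_1}(2t)^{n_2}$, and the filling rule ensures $n_2\le n_1$. Given the filled history, the family is determined by the initial positions of the holes and by the silent hops, because a hole must follow every link it meets. Thus a hole cannot collect factors $2t$ from a long chain of links without paying for as many silent hops.

Group the cycles into clusters connected through shared sites. Let $\zeta_X$ be the total relative weight of the clusters that visit exactly the set $X$. It is real, depends only on the part of the history touching $X$, and vanishes unless $X$ is connected. Since $|X|\le N+2n_1$, summing over initial positions and silent hops gives, for any $a>0$ and every history,

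$$e^{a|X|}|\zeta_X|\le(1+\bar z)^{|X|}-1\le2^{|X|}\bar z,\qquad \bar z=4ze^a\exp[2d\beta t(1+2t)e^{2a}],\tag{8}$$

provided $\bar z\le1$. At most $(2de)^n$ connected sets of size $n$ contain a given site. For a suitable $a=a(d)$ we thus have $\sum_{X\ni x}e^{4|X|}\sup|\zeta_X|\le\epsilon$, where $\epsilon=z/z_0$.

The Kotecký–Preiss theorem [11] then exponentiates the sum over disjoint clusters. For $\epsilon\le1$ the trace equals

$$\int w\,\exp\sum_X\Phi_X,\qquad|\Phi_X|\le\phi_X,\qquad\sum_{X\ni x}\phi_Xe^{3|X|}\le\epsilon .\tag{9}$$

Here $\Phi_X$ is real and has the same locality properties as $\zeta_X$, and the numbers $\phi_X$ do not depend on the history or the insertions. The same formula holds on any subset of $\Lambda$.

In particular the weights in (9) are positive. By spin rotation symmetry, the left side of (3) is $\frac32\langle S_x^+(\tau)S_y^-\rangle$, so (A) is proved. It follows that the structure factor and the static susceptibility take their maximum only at the wave vector $(\pi,\dots,\pi)$.

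We record three more consequences of (9). First, a change of the history, or a restriction on the holes, that is confined to a set $Y$ of sites changes the exponent by at most $2\epsilon|Y|$.

Second, let $\epsilon\le1/8$, let the insertions have norm at most 1, and divide (9) by the partition function $Z$. The resulting measure has mass at most 1, and

$$\text{the density of links at prescribed bonds and times is at most }\prod2J_{xy}.\tag{10}$$

Indeed, forbidding holes on these links costs $e^{4\epsilon}\le2$ per link. They then become insertions of $J_{xy}P_{xy}$, and (5) applies.

Third, the function $L^{-d}\ln[Z(z)/Z(0)]$ is convex in $\ln z$, with derivative $\delta$. It is at most $z/z_0$ by (9). It is at least $\ln(1+cz)$, since dropping the hopping lowers $Z$. Hence $cz\le\delta\le Cz$ for small $z$, and it suffices to prove (4) uniformly for small $z$.

To prove (B) we measure each spin. The outcomes are unit vectors $\Omega_x$ with the rotation invariant law

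$$\mathbb P(d\Omega)=\Big\langle\prod_x(1+\eta_x\Omega_x\cdot\mathbf S_x)\Big\rangle\prod_xd\Omega_x ,\tag{11}$$

where $d\Omega$ is normalized and $\mathbf S_x$ is the original spin. For $x\ne y$ we have $\mathbb E\,\Omega_x\cdot\Omega_y=\frac19\eta_x\eta_y\langle\mathbf S_x\cdot\mathbf S_y\rangle$. Write $u_x=\Omega_x^z$. All scales below are powers of 2. We set

$$\nu=\frac1{100d},\qquad(p,\alpha)=\begin{cases}(8/9,\ 5/4),&d\ge4,\\(8/5,\ 3/4),&d=3,\end{cases}\tag{12}$$

and let $r=r(R)$ be the largest scale not exceeding $(\ln R)^p$. Then $r^\alpha\gg\ln R$ and $\alpha\le d-2-\frac14$. Throughout, $R$ is large, $L\ge16R$ and $\epsilon\le\nu/100$.

Our first estimate concerns spin currents. Let $F=\sum a_{xy}(u)\,(\Omega_x\times\Omega_y)^z$, summed over $x$ in a set $U$ and $0<|x-y|_\infty\le2r$. The coefficients may be arbitrary functions of all the $u_x$, with $|a_{xy}|\le A$. We claim that

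$$\ln\mathbb E\,e^F\le R^\nu A^2|U|\qquad\text{for }R^{-2}\le A\le R^{-\nu}.\tag{13}$$

Let $K=\lceil4\ln R\rceil$, and surround each pair by a cube $B$ of radius $K^5$. Split the pairs into $N=(\ln R)^{O(1)}$ classes, in each of which the cubes are more than $K^5$ apart. We use Hölder's inequality and $e^s\le e^{s^2}(1+s)$ for $|s|\le\frac12$. It is then enough to show, for a class of $k$ pairs with currents $\mathcal J_j$ and coefficients $|a_j|\le A'=NA$, that

$$\mathbb E\prod_j(1+a_j\mathcal J_j)\le\exp\big[k(M^2A'^2+CA'e^{-K})\big],\qquad M=R^{\nu/3}.\tag{14}$$

Expand the product and integrate over the azimuths at fixed $u$. A site outside the selected pairs gives the factor $1+\eta_xu_xS^z_x$. A selected pair gives
$$\tfrac1{8\mathrm i}(1-u_x^2)(1-u_y^2)\,(S_x^-S_y^+-S_x^+S_y^-).$$
So the current is imaginary in a representation with positive weights. Each choice of pairs and orientations defines by (9) a positive measure on $u$ and the history. It obeys (10), because integration over $u$ turns the diagonal factors into the identity.

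For $|X|>K^5$ write $e^{\Phi_X}=e^{-\phi_X}(1+g_X)$, where $0\le g_X\le4\phi_X$. Expanding the product *marks* each such $X$, independently given the rest, with probability at most $4\phi_X$.

Let $\theta=1/|B|$. Give a cube one point for each link touching it during $(0,\theta]$, or $K$ points if that link is longer than $K^3$. Give it $K$ further points if a marked set meets it. Call the cube *obstructed* if it has at least $K$ points. For any set $I$ of cubes, the exponential of their total number of points has integral at most $C^{|I|}$. For the links this follows from (10) and $\sum_{|y|>K^3}J_{0y}e^{2K}\le1$. For the marks it follows from (9), as a connected set $X$ meets at most $1+|X|/K^5$ cubes. The mass on which all cubes of $I$ are obstructed is therefore at most $(Ce^{-K})^{|I|}$.

Now fix $u$, the marks, and everything except the interiors of the cubes that meet no marked set. The weight factorizes over these cubes, because a connected set with $|X|\le K^5$ meets only one of them. Cube $j$ contributes $Z_j+\frac{a_j}{2\mathrm i}(Y_j^+-Y_j^-)$. Here $Z_j\ge0$ is its weight without the pair, and $Y_j^\pm\ge0$ are its weights with the two orientations.

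Suppose the unobstructed part of $Y_j^\pm$ is at most $MZ_j$. Then this contribution has modulus at most $(1+M^2A'^2)Z_j$ plus $A'$ times the obstructed parts. Summing over the set of cubes that carry an obstructed pair, including those that meet a marked set, gives (14).

To compare $Y^\pm_j$ with $Z_j$, note that the inserted pair moves an up spin from one site to the other. For $d\ge4$, join the two sites by a shortest path, with $n\le2dr$ bonds. The same change of spins is produced by one exchange on each bond, in a suitable order: move the last up spin on the path to its end, the previous one to the place just vacated, and so on. For $d=3$, use instead the single long bond between the two sites, with $n=1$.

Let $V$ be the set of sites connected to the path by links in $(0,\theta]$. In an unobstructed cube $V$ lies inside the cube, and $|V|\le n+1+K$. Map the times of the links in $V$ affinely from $(0,\theta]$ to $(\theta/K,\theta]$. Then replace the pair by the $n$ exchanges, placed in $(0,\theta/K)$. This map is injective, its Jacobian is at least $1/4$, and the factors at time 0 do not decrease. The ratio of weights is thus at most
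$$4e^{2\epsilon|V|}\,n!\prod_{\rm path}\frac{2K}{\theta J_{xy}} .$$
Its logarithm is at most $8\epsilon\ln R+O(r\ln\ln R)$ for $d\ge4$, and at most $8\epsilon\ln R+O(\sqrt r)$ for $d=3$. By (12) it is below $\ln M$ in both cases, which proves (13).

Our second estimate is a local form of (7). Let $B_1,\dots,B_k$ be cubes of side $R$ whose concentric triples $3B_i$ are disjoint, and suppose $\epsilon(3R)^d\le1$. Let $h=\nabla^*g$, with $h$ and $g$ supported in $\bigcup B_i$ and $|h_x|\le1$. We claim that

$$\ln\mathbb E\,e^{\sum h_xu_x}\le C_d\|g\|^2+CkR^{d-2}\ln^2R .\tag{15}$$

Given the $S^z_x$, the $u_x$ are independent with means $\frac13\eta_xS_x^z$. So the expectation is at most $e^{\|h\|^2/2}\langle e^X\rangle$, with $X=\frac13\sum h_x\eta_xS_x^z$. By (9) we may exclude holes from the cubes $3B_i$, at the cost of a factor $e^{Ck}$. We then apply (6), whose first term is at most $C_d\|h\|^2\le C_d\|g\|^2$.

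Let $Z'(h)$ be the partition function with these holes excluded and with the field term $-\sum h_x\eta_xS_x^z$ added. It remains to show that $\ln[Z'(h)/Z'(0)]$ is within $CkR^{d-2}\ln^2R$ of a number independent of $z$, since at $z=0$ we have (7).

Write each $P_{xy}$ that leaves a cube $3B$ in terms of $S^\pm$, $S^+S^-$ and $S^-S^+$. At its inner end replace $S^\pm$ by $S^\pm+1/R$. Also add a transverse field term $-\lambda\sum_{x\in B}(S_x^++S_x^-)$ with $\lambda=R^{-2}$. These changes are Hermitian and have norm $O(R^{d-2})$ per cube.

Now expand in the bonds leaving the cubes. By (9) the exterior weights are nonnegative. Up to a power of $R$, each cube contributes the value at $y=R$ of

$$Z_\omega(h,\lambda,y)={\rm Tr}\,\mathcal T\,e^{-\int_0^\beta\left(H_{3B}-\sum_B[h_x\eta_xS^z_x+\lambda(S_x^++S_x^-)]\right)d\tau}\prod_j\big(1+yS^{\pm}_{x_j}(\tau_j)\big).\tag{16}$$

Here $H_{3B}$ is the Heisenberg Hamiltonian of the cube and $\omega$ is the list of boundary factors. Each boundary link gives at most two factors. Let $n$ be the number of these links, let $n'$ of them end in $2B$, and put $\bar n=n/R+n'$. Define $W_y(\lambda)=\ln[Z_\omega(h,\lambda,y)/Z_\omega(0,\lambda,y)]$. We show that for every $\omega$,

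$$|W_R(R^{-2})-W_0(R^{-2})|\le C(R^{d-2}+\bar n)\ln^2R .\tag{17}$$

This suffices. The number $W_0$ depends on neither $\omega$ nor $z$. The weight $e^{\pm C\bar n\ln^2R}$ merely rescales the boundary couplings, which is a Hermitian change of norm $O(R^{d-2}\ln^2R)$.

The proof of (17) uses the Lee–Yang property of the Heisenberg model [12]. A polynomial is *stable* if it has no zero with all variables in the upper half plane. Products, nonnegative combinations of first derivatives, and setting a variable to zero all preserve stability, unless the result vanishes identically. A real stable polynomial $\mathcal F$ of degree at most one in each variable satisfies $\partial_i\mathcal F\,\partial_j\mathcal F\ge\mathcal F\,\partial_i\partial_j\mathcal F$ [13].

Trotterize (16). Encode a gate $G$ on a set $X$ by the polynomial $\sum\langle A'|G|A\rangle\,\xi^{A'}\bar\xi^{X\setminus A}$, where $A,A'$ are the sets of up spins. The trace is obtained by multiplying these polynomials and applying $\partial_\xi+\partial_{\bar\xi}$ at zero to each pair of joined legs. All the gates are stable:

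- The gate $1+2sP_{xy}$ gives a quadratic form in four variables, whose three pairings have coefficients $1$, $s$ and $1+s$. It has exactly one positive eigenvalue, so it is stable [13].
- A diagonal gate gives a linear form with positive coefficients.
- The gate $1+yS^-$ gives $\xi+\bar\xi+y$.
- The gate $y^{-1}(1+yS^+)$ gives $y^{-1}(\xi+\bar\xi)+\xi\bar\xi$.

Assign a separate variable to every boundary factor and every Trotter factor of the transverse field, namely $y$ for $S^-$ and $1/y$ for $S^+$. The trace is then a stable polynomial $\mathcal F$. It is homogeneous, by conservation of $S^z$. For a field variable $y_j$, the quantity $p_j=\partial\ln\mathcal F/\partial\ln y_j$ is nonincreasing in every boundary variable.

Passing from $y=1/R$ to $y=R$ multiplies each boundary variable by $e^{\pm A}$, where $A=2\ln R$. Both values of $p_j$ therefore lie between those obtained from $y=1/R$ by multiplying all boundary variables by $e^{A}$, or all by $e^{-A}$. By homogeneity, multiplying all of them by $e^a$ amounts to replacing $S^\pm$ by $e^{\pm a}S^\pm$ in the transverse field.

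Let $\Psi(a)$ be $\ln Z_\omega$ at $y=1/R$ after this replacement. It is convex, and $\sum_jp_j$ is a constant minus $\Psi'(a)$. Also, $\lambda\partial_\lambda\ln Z_\omega$ is a constant plus a signed sum of the $p_j$. In the Trotter limit we get

$$\Big|\lambda\partial_\lambda\ln\frac{Z_\omega(h,\lambda,R)}{Z_\omega(h,\lambda,1/R)}\Big|\le\Psi'(A)-\Psi'(-A)\le\frac{\Psi(2A)+\Psi(-2A)-2\Psi(0)}{A}.\tag{18}$$

Take a function $\varphi$ equal to 1 on $B$ and to 0 outside $2B$, with gradient $O(1/R)$. Conjugation by $e^{a\sum\varphi_xS^z_x}$ removes $a$ from the field. For $|a|\le2A$ it changes the Hermitian part of $H_{3B}$ by at most $Ca^2R^{d-2}$ in norm. So (5) gives
$$\Psi(a)\le\ln Z_\omega(h,\lambda,0)+Ca^2R^{d-2}+2n/R+Cn'|a| .$$
Positivity gives $\Psi(0)\ge\ln Z_\omega(h,\lambda,0)$. Thus (18) is at most $C(R^{d-2}+\bar n)\ln R$, and $|W_{1/R}-W_0|\le2n/R$.

Integrate (18) from $\lambda=R^{-2}$ to $\lambda=R^4$, both for $h$ and for $0$. This reduces (17) to a bound on $W_R(R^4)$ and $W_0(R^4)$.

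At $\lambda=R^4$, a longitudinal field $\pm R^2h$ changes $\ln Z_\omega$ by at most $C(R^d+n\ln R)$. To see this, remove the boundary factors using (5) and positivity, drop the exchange, and compute for independent spins. Since $\ln Z_\omega$ is convex in $h$, the field $h$ itself changes it by at most $R^{-2}$ times this amount. This proves (17) and (15).

Our third estimate gives order at a fixed scale. Put $3\mu=10^{-3}$, and let $m_q$ be the mean of $\Omega_x$ over a cube $q$. An $s$-cube means a cube of the dyadic grid of side $s$. For each scale $\ell$ there are $\beta_0$ and $\kappa_0$, depending only on $d$ and $\ell$, such that the following holds for $\beta\ge\beta_0$ and $\kappa\le\kappa_0$. If $s$ is large, and $z$ is small depending on $s$, then for any $k$ distinct $s$-cubes

$$\mathbb P\big(\text{in each, the mean of }|m_q|^2\text{ over its }\ell\text{-cubes is below }3\mu\big)\le e^{-cks^d}.\tag{19}$$

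We first extend the sum rule argument of Ref. 2 to all states of low energy; Ref. 4 contains a result of the same kind. Let $H^0=\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y$ on the torus of side $s$, with ground state energy $E^0$. Take a state of energy $-\mathsf e\,s^d\le E^0+\varepsilon s^d$. The Néel state shows that $\mathsf e\ge d/4-\varepsilon$.

Average the state over spin rotations and lattice symmetries. Let $\hat S_k$ be the structure factor of $\sigma_x=\eta_xS^z_x$. Write $\gamma_k=d^{-1}\sum_i\cos k_i$, and let $\int$ denote the mean over $k$. Then $\int\hat S=\frac14$ and $\int\gamma\hat S=\mathsf e/3d$.

Measure the modes of $\sigma$ with Gaussian noise of variance $1/\lambda_k$, where $\lambda_k$ has the lattice symmetry. This multiplies the transverse exchange by $\exp[-\frac14\int\lambda(1+\gamma)]$. It therefore raises the energy per site by at most $\frac{\mathsf e}6\int\lambda(1+\gamma)$.

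By (7) at $\beta=\infty$, each conditional state has energy at least $E^0+\frac12\|\nabla\langle\sigma\rangle\|^2$. The conditional mean of a mode has at least the variance of its best linear estimator, which is $\lambda\hat S^2/(1+\lambda\hat S)$. Hence

$$\varepsilon\ge d\int(1-\gamma)\,\lambda\Big[\frac{\hat S^2}{1+\lambda\hat S}-\hat g^2\Big],\qquad\hat g^2=\frac{\mathsf e(1+\gamma)}{6d(1-\gamma)} .\tag{20}$$

Choose $\lambda=(\hat S-\hat g)_+/(\hat g\hat S)$ where $\gamma\ge0$ and $|k|>k_0$, and $\lambda=0$ elsewhere. The integrand becomes $(1-\gamma)(\hat S-\hat g)_+^2/\hat S$. By the Schwarz inequality, the integral of $(\hat S-\hat g)_+$ over this region is at most $C_d\sqrt\varepsilon/k_0$. For $s\to\infty$ the sum rule now gives
$$\int_{|k|\le k_0}\hat S\ \ge\ \frac{\mathsf e}{3d}-I_d\sqrt{\frac{\mathsf e}{6d}}-\frac{C_d\sqrt\varepsilon}{k_0}-o(1),\qquad I_d=\int\gamma_+\sqrt{\frac{1+\gamma}{1-\gamma}} .$$

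It is known that $I_3<0.36$ [2,14]. The integrand is a convex function of $\gamma$, so $I_d\le I_3$ for $d\ge3$. For small $\varepsilon$ the right side thus exceeds $0.009$.

Let $\Pi$ average over $\ell$-cubes, and let $\sigma_<$ be the part of $\sigma$ with $|k|\le k_0$. The Poincaré inequality gives $\|\Pi\sigma\|^2\ge\|\sigma_<\|^2-C_d\ell k_0\|\sigma\|^2$. Take $k_0=c_d/\ell$ and sum over the three spin components. We find an $\varepsilon_\ell>0$ such that the mean $\overline{|\mathbf N_q|^2}$ over $\ell$-cubes has expectation at least $0.02$ in every state with excess energy below $\varepsilon_\ell s^d$. It follows that, as operators,
$$H^0-E^0\ge\varepsilon_\ell s^d\big(0.02-\overline{|\mathbf N_q|^2}\big).$$

Under (11), the variable $Y_q=3\mu-|m_q|^2$ corresponds to an operator $\hat Y_q\le3\mu-\frac19|\mathbf N_q|^2$. With $X_0=9\varepsilon_\ell\ell^d\sum\hat Y_q$ we obtain
$${\rm Tr}\,e^{-\beta(H^0-X_0)}\le2^{s^d}e^{-0.009\beta\varepsilon_\ell s^d}\ {\rm Tr}\,e^{-\beta H^0}.$$

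In the t-J model, decoupling an $s$-cube and making it periodic changes the logarithm of such a trace by at most $Cs^{d-1}$. Dropping the tail changes it by at most $C_d\beta\kappa s^d$, and the sectors with holes are negligible for small $z$. For suitable $\beta_0,\kappa_0$, subtracting $X_0$ from $H$ in $k$ cubes therefore lowers $\ln Z$ by at least $ks^d$. By convexity, subtracting $\lambda\sum\hat Y_q$ with small $\lambda$ lowers it by at least $c\lambda ks^d$.

Since $e^{\lambda Y}\le e^{\lambda^2}(1+\lambda Y)$ and $1+\lambda\hat Y\le e^{\lambda\hat Y}$, inequality (6) gives $\ln\mathbb E\,e^{\lambda\sum Y_q}\le(C\lambda^2-c\lambda)ks^d$. A small fixed $\lambda$ proves (19).

We now carry the order to all scales. Extend $\Omega$ to be constant on unit cells, and let $m_s(\xi)$ be its mean over the cube of side $s$ centered at $\xi$. For a unit vector $e$ and $|m|\le1$, put
$$D_e(m)=\max(2\mu-e\cdot m,\ |e\times m|).$$
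This function is convex in $m$, and 1-Lipschitz in each of $e$ and $m$.

Currents do not control the modulus of $m$, so we define directions by the conformal barycenter [15]. Let $G(e,m)=\chi(|m|)\,\mathsf g(e\cdot m/|m|)$. Here $\chi$ is smooth, vanishes near 0 and equals 1 beyond $\mu$. The function $\mathsf g$ is smooth and strictly increasing, with $\mathsf g(x)=\ln(1+x)$ for $x\ge0$. Let $V_e(m)$ be the gradient of $G$ in $e$ on the sphere.

For a cube $q$, let $e_\rho(q)$ maximize the mean of $G(e,m_\rho(\xi))$ over $\xi\in q$. For an $s$-cube put $e(q)=e_{r(s)}(q)$. If the mean of $D_{e_0}(m_\rho)$ over $q$ tends to zero, the function being maximized tends in $C^2$ to $\mathsf g(e\cdot e_0)$. That function has a unique, nondegenerate maximum at $e_0$.

We can therefore fix $\vartheta,c_0\in(0,\mu/2)$ with the following property. If the mean of $D_{e_0}(m_\rho)$ over $q$ is at most $3\vartheta$, then $|e_\rho(q)-e_0|\le c_0/2$ and

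$$c\,|e-e_\rho(q)|\le\big|\text{mean over }q\text{ of }V_e(m_\rho)\big|\le C\,|e-e_\rho(q)|\qquad\text{for }|e-e_0|\le c_0 .\tag{21}$$

The upper bound holds without any restriction.

Where $e\cdot m\ge\mu$, the vector $V_e(m)=(m-(e\cdot m)e)/(|m|+e\cdot m)$ is the stereographic coordinate. For a unit vector $v\perp e$, its Cauchy–Riemann equations read

$$\frac{d}{d\sigma}\,v\cdot V_e(m)=\nabla\mathcal U(m)\cdot\Big(m\times\frac{dm}{d\sigma}\Big),\qquad\mathcal U(m)=\frac{(e\times v)\cdot m}{|m|\,(|m|+e\cdot m)} .\tag{22}$$

We extend $\mathcal U$ from this part of the unit ball to a smooth function of compact support.

Call an $R$-cube $Q$ *good* if it satisfies two conditions:

- $|e(Q')-e(Q)|\le R^{-\nu}$ for all $R$-cubes and $R/2$-cubes $Q'\subset3Q$;
- $D_{e(Q)}(m_R(\xi))\le\vartheta-R^{-\nu/2}$ for all $\xi\in Q$.

Otherwise call it *bad*. We shall prove, for $R_0\le R\le L/16$, that

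$$\mathbb P(k\text{ given distinct }R\text{-cubes are all bad})\le e^{-kR^\alpha}.\tag{23}$$

Let $s_*$ be the largest scale below $R^{1-10\nu}$. Call $Q$ *tame* if there is a family $\mathcal E$ of exceptional dyadic cubes in $3Q$, of sides at most $s_*$, such that

$$\sum_{\mathcal E}({\rm side})^{d-2}\le R^{d-2+5\nu},\qquad D_{e(q)}(m_\rho(\xi))\le\vartheta-2R^{-\nu/2}.\tag{24}$$

The second condition is required for $\rho\in\{r/2,r\}$, for all $\xi\in3Q$ outside $\mathcal E$, and for each $s_*$-cube $q\subset3Q$ that is equal or adjacent to the one containing $\xi$. Note that $r(s_*)$ and $r(R/2)$ belong to $\{r/2,r\}$.

We bound the probability that $k$ cubes are tame and bad, and the probability that $k$ cubes are not tame, each by $e^{-ckR^{\alpha+\nu}}$. For large $R$ this gives (23). In each estimate we may keep a fixed fraction of the cubes that are far apart and fail for the same reason. The exponents then add, so we write most estimates for one cube.

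Suppose first that $Q$ is tame. Form a graph whose vertices are the pairs $(q,\rho)$, with $q\subset3Q$ an $s_*$-cube and $\rho\in\{r/2,r\}$. Join $(q,\rho)$ to $(q',\rho)$ when $q,q'$ share a face, and join $(q,r/2)$ to $(q,r)$.

To each edge and each $\xi\in q$ we attach a path of vectors $m$. For the first kind of edge, it is $m_\rho$ along the segment from $\xi$ to its translate in $q'$. For the second kind, it is the straight path from $m_{r/2}(\xi)$ to $m_r(\xi)$, and the segment is the point $\xi$.

Call an exceptional cube *large* if its side is at least $R^{1/4}$, and *small* otherwise. Let $\Gamma$ be the fraction of $\xi\in q$ whose segment meets a large cube, plus $s_*/|q|$ times the volume of the small cubes in $q\cup q'$. By (24), the mean of $\Gamma$ over the edges is at most
$$CR^{5\nu}(s_*/R)^2+Cs_*R^{1/2}R^{-2+5\nu}\le CR^{-15\nu}.$$

If $\Gamma<\vartheta$, then (21) applies at both ends of the edge with $e_0=e(q)$. Let $e$ be the point nearest to $e_\rho(q)$ in a fixed net of mesh $1/R$. Integrate the right side of (22) along the paths that avoid the large cubes, sum over $\xi$, and divide by $|q|$. Write the result as $v\cdot X$. Identity (22) holds outside the exceptional cubes, and both of its sides are bounded inside them. So (21) gives

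$$|e_\rho(q)-e_{\rho'}(q')|\le C\,(|X|+\Gamma+1/R).\tag{25}$$

If $\Gamma\ge\vartheta$, this holds trivially with $X=0$.

Assume that the mean of $|X|$ over the edges is at most $R^{-15\nu}$. The $L^1$ Poincaré inequality on the graph gives a unit vector $\bar e$ from which the $e_\rho(q)$ differ on average by at most $C(R/s_*)R^{-15\nu}\le CR^{-5\nu}$. Average the upper bound in (21) over the $q\subset Q'$, and use the lower bound for $Q'$. This gives $|e(Q')-\bar e|\le CR^{-5\nu}$, and with it the first condition for goodness. The vector $m_R(\xi)$ is within $Cr/R$ of a mean of $m_r$, so the second condition follows from (24) and convexity. Thus $Q$ is good.

Hence, in a tame and bad cube, $\sum v\cdot X\ge cR^{-15\nu}(R/s_*)^d$ for some choice of the $v$. On each edge, $v$ is either zero or one of four fixed unit vectors. Fix this choice, the net points, and the large cubes. By (24) the number of possibilities is at most
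$$\exp\big[C\ln R\,\big(R^{3(d-2)/4+5\nu}+R^{1/10}\big)\big].$$

Let $F$ be the sum multiplied by $A|q|/s_*$, where $A=R^{-1-7\nu}$. The event then implies $F\ge cR^{d-2-12\nu}$.

Write $\nabla\mathcal U(m)=\int\mathrm ik\,\hat{\mathcal U}(k)e^{\mathrm ik\cdot m}d^3k$ and take real parts. Each Fourier component of $F$ is a sum of currents $\hat k\cdot(\Omega_x\times\Omega_y)$ of range at most $2r$, where $\hat k=k/|k|$. Its coefficients depend only on the components $\hat k\cdot\Omega$, and they are bounded by $CA(1+|k|)^{-4}$.

By rotation invariance, (13) applies about every axis $\hat k$. Jensen's inequality in $k$ then gives $\ln\mathbb E\,e^F\le CR^{d-2-13\nu}$. Chebyshev's inequality and the union bound leave the probability $\exp(-cR^{d-2-12\nu})$ per cube, which is enough.

It remains to bound the probability of not being tame. We do this first for $R\le R_1$, where $R_1$ is any fixed scale and $z$ is small depending on $R_1$. We use (15) on the cubes $4Q$.

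A difference of two means at scales $s$ and $2s$, taken within a cube of side $10s$, has the form $\sum h_x\Omega_x$ with $\sum h_x=0$. By the Poincaré inequality, $h=\nabla^*g$ with $\|g\|^2\le C_ds^{2-d}$. Take $N$ such differences with bounded overlap. Choosing a component and $N$ signs, we get from (15), for $\tau\le1$,

$$\mathbb P(\text{their mean length}\ge\tau)\le3\cdot2^N\exp\big[-c_dN\tau^2s^{d-2}+CR^{d-2}\ln^2R\big].\tag{26}$$

Fix $\ell=\ell(d)$ so that $\sum_{s\ge\ell}s^{-1/4}\le\mu$ and $c_d\ell^{1/2}\ge2$. This fixes $\beta_0$ and $\kappa_0$.

Call an $s$-cube $q$ *rough* if $|m_s(\xi)-m_{2s}(\xi')|>s^{-\nu}$ for some $\xi,\xi'\in3q$. By multilinear interpolation, only windows aligned with the lattice need to be tested. Outside an event of probability $e^{-cR^{d-2+\nu}}$, the following hold in $3Q$.

1. For each $s\in[r/2,s_*]$ there are at most $R^{3\nu}(R/s)^{d-2}$ rough $s$-cubes. This follows from (26) with $\tau=s^{-\nu}$. The choice of positions costs $C\ln R$ per cube, which is much less than $s^{d-2-2\nu}$.
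2. In each $s_*$-cube, the mean of $|m_q|$ over its $\ell$-cubes is at least $3\mu$. This follows from (19) and $|m_q|\le1$.
3. In each $s_*$-cube and for each $s\in[\ell,r)$, the means over the $s$-cubes differ from those over their parents by at most $s^{-1/4}$ on average. This follows from (26), since $N=(s_*/s)^d\ge R^{d-1}$.

Let $\mathcal E$ consist of the rough cubes, the $s_*$-cubes in which they cover a fraction above $R^{-\nu}$, and the neighbors of these $s_*$-cubes. By property 1, the first bound in (24) holds.

For $\xi$ and $q$ as in (24), the vector $m_\rho(\xi)$ is within $Cr^{-\nu}$ of the value $\bar m$ of $m_{2s_*}$ at the center of $q$. By properties 2 and 3, the means over the $r$-cubes in $q$ have average length at least $2\mu$. Hence $|\bar m|\ge2\mu-o(1)$ and $e(q)=\bar m/|\bar m|+o(1)$ as $R\to\infty$. So $D_{e(q)}(m_\rho(\xi))=o(1)$, and $Q$ is tame.

This proves (23) for $R_0\le R\le R_1$, with $R_0$ independent of $R_1$. Now choose $R_1$ so that $r(R_1)\ge2R_0$, and fix the bound on $z$ accordingly.

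For $R>R_1$ we use induction. Let $\mathcal E$ be the family of all bad cubes in $3Q$ with sides in $[r/2,s_*]$. For $\xi$ outside $\mathcal E$, follow the good cubes that contain $\xi$ from side $\rho$ up to side $s_*$. This gives
$$D_{e(q)}(m_\rho(\xi))\le\vartheta-r^{-\nu/2}+Cr^{-\nu}\le\vartheta-2R^{-\nu/2}.$$

So $Q$ is tame unless, for some $s$, the cube $3Q$ contains at least $N_s=R^{4\nu}(R/s)^{d-2}$ bad $s$-cubes. Among $k$ cubes that fail in this way, at least $ck/\ln R$ have disjoint triples and share the same $s$. By (23) at scale $s$, this has probability at most
$$C^k\ln R\ \exp\Big[-\frac{ck}{\ln R}\,N_s\,(s^\alpha-C\ln R)\Big]\le e^{-kR^{\alpha+\nu}}.$$
Here we used $s^\alpha\ge(r/2)^\alpha\gg\ln R$ and $N_ss^\alpha\ge R^{\alpha+4\nu}$. This completes the induction, and no further restriction on $z$ has been needed.

Finally take $R=L/16$. With probability tending to one, all $16^d$ cubes are good. Their directions then agree up to $CR^{-\nu}$, so $|m_\Lambda|\ge\mu$. Therefore

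$$\liminf\ \langle|\mathbf N_\Lambda|^2\rangle=9\liminf\ \mathbb E|m_\Lambda|^2\ge9\mu^2=10^{-6}.\tag{27}$$

This is statement (B), the central result of the paper.

In conclusion, the Néel background assumed in Ref. 6 can be derived from the t-J Hamiltonian when the holes are dilute at fixed temperature, for any $t/J$. In every dimension, including the square lattice, the spin correlations keep the Néel sign at all distances, so no spiral forms in this regime. For $d\ge4$, and for $d=3$ with any sufficiently weak nonzero tail (2), the long range order itself survives a nonzero density of holes.

These results have definite limits. The allowed doping is very small and depends on the temperature, so we say nothing about the ground state or the degenerate hole liquid. Nor do we derive the damping term of Ref. 6. In $d=2$ there is no long range order at $T>0$ [16]. The case $d=3$, $\kappa=0$ remains open. There our proof of (13) needs $r\ll\ln R$, while the induction needs $r^\alpha\gg\ln R$ with $\alpha<1$. The tail is used only to remove this conflict.
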